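# The Manin–Peyre conjecture implies Malle's conjecture for reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Manin–Peyre conjecture, for ample heights on smooth projective unirational varieties, implies Malle's conjecture, with an explicit leading constant, for all finite Coxeter groups ordered by Artin conductor. In particular it implies Bhargava's conjecture in every degree. It also implies the Cohen–Lenstra–Martinet average of the $\ell$-torsion in class groups of $S_n$-fields, for all $n$ and all primes $\ell\nmid n$.

## 1. Introduction

### 1.1. Notation

Let $F$ be a number field of degree $n_F$, with absolute Galois group $\Gamma$ and absolute discriminant $\Delta_F$. Let $\zeta^*$ be the residue of $\zeta_F$ at $1$. Places are denoted by $v$ and finite places by $\mathfrak p$, and $q=N\mathfrak p$. Absolute values satisfy the product formula and are extended to $\overline F_v$. The Haar measure on $F_v$ gives volume $1$ to $\mathcal O_{\mathfrak p}$; it is Lebesgue measure at real places and twice Lebesgue measure at complex places. Thin sets are those of Serre.

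### 1.2. Manin–Peyre conjecture

Let $X$ be a smooth projective unirational $F$-variety and $L$ an ample $\mathbb Q$-divisor. Let $a=a(L)$ be the least real number such that $K_X+aL$ is pseudo-effective. Let $b=b(L)$ be the codimension of the smallest face of the pseudo-effective cone containing that class.

Call $(X,L)$ *split rigid* if $K_X+aL$ has Iitaka dimension $0$ and the complement $U$ of its support satisfies the following: $U_{\overline F}$ is simply connected, $\operatorname{Pic}U_{\overline F}$ is free with trivial Galois action, and $\operatorname{Br}U=\operatorname{Br}F$.

In that case $-K_U=aL|_U$, so an adelic metric on $L$ gives measures $\mu_v$ on $U(F_v)$. Put $\lambda_{\mathfrak p}=(1-1/q)^b$, and $\lambda_v=1$ at infinity. The Tamagawa measure of [BT] is the convergent product
$$\tau=(\zeta^*)^b\Delta_F^{-\dim X/2}\prod_v\lambda_v\mu_v .$$
Let $|\tau|$ be its mass. Let $\chi(L)$ be the integral of $e^{-\langle L,\cdot\rangle}$ over the dual of the effective cone of $U$, for the measure normalized by the lattice dual to $\operatorname{Pic}U$.

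**Conjecture 1.2.1** ([BM], [P1], [BT], [P2]; see [LST], [LS2, §2]). *There is a thin set $Z\subset X(F)$ such that, for every adelic metric on $L$, the number $N(B)$ of points of $X(F)-Z$ of height at most $B$ satisfies:*

1. $N(B)=O(B^a(\log B)^{b-1})$;
2. *if $(X,L)$ is split rigid, then* $N(B)\sim\dfrac{\chi(L)\,|\tau|}{a\,(b-1)!}B^a(\log B)^{b-1}$.

Lehmann and Tanimoto [LT] have shown that this can fail when $L$ is only big. We use ample divisors only.

### 1.3. Malle's conjecture

Malle [M] predicts a formula of the same shape for the number of extensions with a given Galois group. Bhargava [B3] predicted the constant for $S_n$, and Loughran and Santens [LS1] predicted it in general. Bhargava's conjecture is established in the literature for $n\le5$ ([DH], [B1], [B2], [BSW]).

One explanation for the resemblance between the two conjectures is that both are cases of a conjecture on stacks ([D], [ESZB], [DY]). Darda [D] asks how the two predictions compare. The closest earlier work is Yasuda's [Y], which follows a remark in [EV]. It relates Malle's conjecture to points on quotients $\mathbb P^d/G$ by a heuristic comparison of zeta functions, and it leaves the constants aside. We give a proof, with constants, that the conjecture for *varieties* already contains Malle's conjecture for a large class of groups.

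### 1.4. Principal results

A *pair* $(G,V)$ is a finite étale $F$-group scheme $G$ with a faithful representation $V$ of dimension $r$ such that $\det G\subset\{\pm1\}$. We also write $G$ for $G(\overline F)$.

Put $f(g)=\operatorname{codim}V^g$. Elements with $f(g)=1$ are *reflections*; they have order two. Let $k$ be the number of orbits of $G\rtimes\Gamma$ on the reflections. We call $(G,V)$ a *reflection pair* if $G\ne1$ is generated by reflections and $\Gamma$ preserves each conjugacy class of reflections. Every finite Coxeter group is an example, over a field of definition of its reflection representation.

For almost all $\mathfrak p$, a class $\sigma\in H^1(F_{\mathfrak p},G)$ has a cyclic inertia group $\langle g\rangle$, and we set $f(\sigma)=f(g)$. We call $\sigma$ *simple* if $f(\sigma)\le1$.

A *conductor* is a family of functions $D_v:H^1(F_v,G)\to(0,\infty]$ such that, for almost all $\mathfrak p$, one has $D_{\mathfrak p}(\sigma)\ge q^{f(\sigma)}$, with equality for simple $\sigma$. The Artin conductor of $V$, studied in this setting by Kedlaya [K], is an example. The value $\infty$ allows local conditions. Put
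$$D(\varphi)=\prod_vD_v(\varphi_v),\qquad m_v=\sum_{\sigma\in H^1(F_v,G)}\frac1{|\operatorname{Aut}\sigma|\,D_v(\sigma)} .$$

A class $\varphi\in H^1(F,G)$ is *generic* if it is surjective on the absolute Galois group of the splitting field of $G$. For constant $G$, this means that $\varphi$ is surjective.

**Theorem A.** *Assume Conjecture 1.2.1 over $F$. For every reflection pair and every conductor,*
$$\sum_{\substack{\varphi\text{ generic}\\D(\varphi)\le T}}\frac1{|\operatorname{Aut}\varphi|}=\Big(\frac{(\zeta^*)^k}{2^k(k-1)!}\prod_{v\mid\infty}m_v\prod_{\mathfrak p}\Big(1-\frac1q\Big)^km_{\mathfrak p}+o(1)\Big)T(\log T)^{k-1}.$$

This is the constant of [LS1] with Brauer factor $1$. Part (2) of the conjecture is used for a single rational variety $X_G$. Part (1) is used for $X_G$ and for finitely many similar varieties attached to twisted subgroups.

**Corollary B.** *Assume Conjecture 1.2.1 over all number fields, and let $n\ge2$.*

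1. *Bhargava's conjecture holds: the $S_n$-extensions of $F$ of degree $n$ are counted by Theorem A, with $k=1$ and $D$ the norm of the discriminant.*
2. *Malle's conjecture holds for every transitive subgroup of $S_n$ that contains a transposition and occurs over $F$.*
3. *The number of all degree $n$ extensions of $F$ with discriminant of norm at most $T$ is asymptotic to $c_{F,n}T$, with $c_{F,n}>0$.*

**Corollary C.** *Assume Conjecture 1.2.1 over $\mathbb Q$. Let $n\ge2$ and let $\ell\nmid n$ be prime. Over $S_n$-fields $K$ of degree $n$ and signature $(r_1,r_2)$, ordered by discriminant, the average of $|\mathrm{Cl}(K)[\ell]|$ is $1+\ell^{-(r_1+r_2-1)}$.*

This is the value given by the heuristics of Cohen, Lenstra and Martinet. The classical unconditional cases are $(n,\ell)=(2,3)$ and $(3,2)$ ([DH], [B1]).

### 1.5. Overview

On the quotients used in [Y], torsors of very different conductors contribute to the points of a given height, and the count does not isolate the torsors of a given conductor. In Section 2 we build a different compactification of a linear quotient. On it, the main points of height $B$ lie over torsors of conductor $B^2$, and each such torsor carries a very dense lattice of them.

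Section 3 contains the local computations. In Section 4 we count the points above a torsor and outside an arbitrary thin set, uniformly in the torsor. In Section 5 we compare this count with the conjecture. A second ample divisor provides the tail estimates. Section 6 contains the corollaries.

We borrow the description of a quotient by twists from [Y], the use of $V\oplus V^*$ to obtain the Artin conductor from [WY], and Dörge's divided differences [Dö].

### 1.6. Questions and remarks

Our results are implications between conjectures, and they give no new unconditional count of fields. They do not reach all finite groups. The construction uses that a reflection fixes a subspace of codimension exactly two in $V\oplus V^*$. We do not know whether the ample case of Conjecture 1.2.1 implies Malle's conjecture in general, or whether smooth Fano varieties would suffice for Theorem A.

## 2. A variety attached to a representation

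In Sections 2–4, $(G,V)$ is any pair with $G\neq1$, and no conjecture is assumed.

**2.1.** In this paragraph we construct a projective variety $X_0$.

Put $Y=V\oplus V^*$. Let $Y^\flat$ be the complement of the subspaces $Y^g$ with $f(g)\ge2$; these have codimension at least $4$. A product of two distinct reflections has determinant $1$, hence $f\ge2$. So the stabilizer of a point of $Y^\flat$ is trivial or is generated by one reflection.

For a reflection $s$, write $Y^s=\{x_s=x_s'=0\}$, where $x_s$ is a linear form on $V$ and $x'_s$ is a linear form on $V^*$.

Consider the polynomials on $Y$ that transform by $\det$ and vanish at all points with nontrivial stabilizer. They form an $F[Y]^G$-module. Choose homogeneous generators $J_i$, of degrees $d_i\ge1$.

**Lemma 2.1.1.** *On $Y^\flat$, the $J_i$ generate the ideal of the disjoint union of the $Y^s\cap Y^\flat$.*

*Proof.* Let $y\in Y^\flat(\overline F)$. By the Chinese remainder theorem, there is a polynomial $Q$ that vanishes on the non-free locus, vanishes to order two at the other points of $Gy$, and has a prescribed $1$-jet at $y$. We may prescribe $1$ if $y$ is free, and $x_s$ or $x'_s$ if $y\in Y^s$. Then $\sum_g\det(g)g^*Q$ has the same jet up to a nonzero factor. Nakayama's lemma concludes. ∎

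Fix even integers
$$w\ge2(r+1)n_F+2,\qquad N>|G|\,w\prod_i(wd_i-1),$$
and put $a=2rw+N$. Let $\mathcal S$ be the normalization of
$$F[Y][t,u_1,\dots,u_N,(J_i/t)_i].$$
The coordinates $\tilde y$ of $Y$ have degree $w$, while $t$ and the $u_i$ have degree $1$. The group $G$ acts on $t$ by $\det$ and trivially on the $u_i$. Define
$$X_0=\operatorname{Proj}\mathcal S^G,\qquad L_0=\tfrac12\operatorname{div}(t^2).$$
The $\mathbb Q$-divisor $L_0$ is ample.

The functions $y=\tilde y/t^w$ and $z=u/t$ identify $\{t\ne0\}$ with $E/G$, where $E=Y\oplus\det^{\oplus N}$. We write $\xi=(y,z)$ and $d=\dim E$. The standard volume form $\eta$ on $E$ is invariant.

Let $U\subset X_0$ be the open set where $u\ne0$ and $\tilde y\in Y^\flat$. The group $G$ acts freely on $E^\flat=\{y\in Y^\flat,\ z\ne0\}$, and $U^\flat:=E^\flat/G$ equals $U\cap\{t\ne0\}$. The complement of $E^\flat$ in $E$ has codimension at least two.

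**Lemma 2.1.2.**

1. *$U$ is smooth. The divisor $U-U^\flat$ has one geometric component $\Theta_c$ for each conjugacy class $c$ of reflections, and $L_0|_U=\frac12\sum\Theta_c$.*
2. *For $s\in c$, the valuation of $\Theta_c$ extends to a monomial valuation on $\overline F(E)$. Its weights are $(1-w)/2$ on $x_s,x'_s$, $-w/2$ on the $s$-invariant coordinates of $Y$, and $-1/2$ on the $z_i$.*
3. *The form $\eta$ has a pole of order $a/2$ along $\Theta_c$.*

*Proof.* Work in the chart $u_1=1$. By Lemma 2.1.1, the locus $t=0$ lies over the $Y^s$. Near it, before taking the quotient, we have the coordinates
$$t,\quad x_s(\tilde y)/t,\quad x'_s(\tilde y)/t,$$
together with the coordinates of $Y^s$ and $u_2,\dots,u_N$. The stabilizer $\{1,s\}$ changes the sign of $t$ and fixes the others. So the quotient is smooth, with $t^2$ in place of $t$. This gives (1) and (2). In these coordinates, $\eta$ is a nonzero constant times $t^{-a}$ times the standard form of the quotient. This gives (3). ∎

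**2.2.** In this paragraph we bound discrepancies.

**Lemma 2.2.1.** *Let $\nu$ be a divisorial valuation of $\overline F(X_0)$, with value group $\mathbb Z$, whose centre is outside $U$. Then $\operatorname{ord}_\nu\eta+a\,\nu(L_0)>0$.*

*Proof.* Extend $\nu$ to $\overline F(E)$, and let $g$ generate the inertia group. We have
$$h:=\nu(L_0)=\max\Big(0,\,-\nu(z_i),\,-\frac{\nu(y_i)}w,\,-\frac{\nu(J_i(y))}{wd_i-1}\Big),$$
where the maximum is over all indices.

A wedge product of logarithmic differentials has at most a simple pole. Also $1+\operatorname{ord}\eta$ is multiplied by the ramification index in a finite extension. So, for any basis $(y_i)$ of linear forms on $Y$,
$$1+\operatorname{ord}_\nu\eta+ah\ \ge\ \sum_i(\nu(y_i)+wh)+\sum_i(\nu(z_i)+h).$$
All the terms on the right are nonnegative. We show that their sum exceeds $1$.

Suppose first that all the $u_i$ vanish at the centre. Then each $\nu(z_i)+h$ is positive, with denominator dividing $|G|w\prod(wd_i-1)$. The choice of $N$ gives the claim.

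Otherwise we may assume $h=-\nu(z_1)$. Put $\tilde y=y/z_1^w$, so that the first sum is $\sum\nu(\tilde y_i)$. The centre of $\tilde y$ lies in $Y^g$ and in a subspace of codimension at least $4$.

Take the $y_i$ to be eigenvectors of $g$. Those with eigenvalue different from $1$ vanish at the centre and form $f(g)$ pairs with inverse eigenvalues. We can arrange that at least $4-2f(g)$ of the others vanish at the centre. Functions fixed by $g$ have integral valuation. So each pair, and each vanishing invariant form, contributes at least $1$. The sum is at least $2$. ∎

**2.3.** In this paragraph we compute the invariants of a resolution.

Blow up $X_0-U$ and resolve singularities. We obtain $\pi:X=X_G\to X_0$, an isomorphism over $U$, and an effective divisor $A$ with support $X-U$ such that $-A$ is $\pi$-ample.

Put $L_\epsilon=\pi^*L_0-\epsilon A$. By Lemmas 2.1.2 and 2.2.1, the divisor $\operatorname{div}\eta+a\pi^*L_0$ is effective, with support exactly $X-U$. Fix a rational $\epsilon>0$ so small that both $L=L_\epsilon$ and $L=L_{2\epsilon}$ are ample and $\operatorname{div}\eta+aL$ is still effective with that support.

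**Proposition 2.3.1.** *Let $L$ be $L_\epsilon$ or $L_{2\epsilon}$.*

1. *Either $a(L)<a$, or $a(L)=a$ and $1\le b(L)\le k$.*
2. *For a reflection pair, $X$ is rational and $(X,L)$ is split rigid, with $a(L)=a$, $b(L)=k$ and $\chi(L)=1$.*

*Proof.* (1) The class $K_X+aL$ is effective, and any face containing it contains all the components of $A$. So if $a(L)=a$, then $b(L)\le\operatorname{rk}\operatorname{Pic}U$. This rank is at most $k$, because $\operatorname{Pic}U^\flat$ is torsion.

(2) By Lemma 2.1.2(2), every nonconstant polynomial on $E$ has negative valuation along each $\Theta_c$. Hence $\mathcal O(U)=F$. So $K_X+aL$ has Iitaka dimension $0$, and $a(L)=a$.

The geometric fundamental group of $U^\flat$ is $G$. The inertia groups of the $\Theta_c$ generate it, so $U_{\overline F}$ is simply connected.

*The Picard group.* The units of $U^\flat$ are constant, so the $\Theta_c$ are linearly independent. Every prime divisor of $U^\flat_{\overline F}$ is cut out by a polynomial whose square is invariant. So the $\Theta_c$ generate the effective cone of $U$.

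The polynomial $P_c=\prod_{s\in c}x_s$ transforms by the character that is $-1$ on $c$ and $1$ on the other reflections. These characters generate $\operatorname{Hom}(G,\mathbb G_m)=\operatorname{Pic}U^\flat_{\overline F}$. Let $Z_c$ be the closure of the divisor cut out by $P_c$. By Lemma 2.1.2(2),
$$\operatorname{div}(P_c^2)=2Z_c+\Theta_c-w|c|\sum_{c'}\Theta_{c'} .$$
So the classes $\delta_c=\frac{w|c|}2\sum\Theta_{c'}-Z_c$ satisfy $2\delta_c=\Theta_c$. They form a basis of $\operatorname{Pic}U_{\overline F}$ fixed by $\Gamma$. Since $L|_U=\sum\delta_c$, we get $b(L)=k$ and $\chi(L)=1$.

*The Brauer group.* Let $I_1,\dots,I_r$ freely generate $F[V]^G$. Their Jacobian $P$ is a constant multiple of $\prod_sx_s$. In the chart $u_1=1$, write
$$\tilde y=(\alpha,\beta),\qquad\beta=\sum_ic_i\,dI_i(\alpha),\qquad\vartheta=P(\alpha)/t .$$
The functions $I_i,c_i,\vartheta,u_2,\dots,u_N$ identify $\{tP(\alpha)\ne0\}$ with the open set $\{P^2\ne0\}$ of $O=\mathbb A^{2r}\times\mathbb G_m\times\mathbb A^{N-1}$. In particular $X$ is rational.

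A component of $\{P^2=0\}$ in $O$ is the image of a divisor $x_s(\alpha)=0$ in the space with coordinates $\alpha,c_i,\vartheta,u_i$. Along this divisor $t$ has a simple zero and $\beta$ is fixed by $s$. So $x_s(\tilde y)/t$ and $x'_s(\tilde y)/t$ are regular there. Thus the generic point of the component maps to $U$.

By purity, every class in $\operatorname{Br}U$ therefore extends to $O$. Modulo $\operatorname{Br}F$, it is a cyclic algebra $(\psi,\vartheta)$ with $\psi\in H^1(F,\mathbb Q/\mathbb Z)$. But $\vartheta$ has a simple zero along the geometrically irreducible divisor $Z_c$ of $U$. The residue there is $\psi$, so $\psi=0$. ∎

## 3. Heights

**3.1.** Let $S$ be a finite set of places containing the infinite places and the divisors of $2|G|$. We take it so large that the constructions of Section 2 extend over $\mathcal O_{F,S}$.

For each $v$, choose a norm on $Y\otimes\overline F_v$ invariant under $G$ and under the Galois group. For $\mathfrak p\notin S$, take the maximum norm of the model. Use the maximum norm for $z$. The functions
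$$h_v(\xi)=\max\big(1,\ \|z\|_v,\ \|y\|_v^{1/w},\ |J_i(y)|_v^{1/(wd_i-1)}\big)$$
are local heights for $L_0$ on $U^\flat(F_v)$.

Let $\kappa_v\ge1$ be local heights for $A$, given by the model outside $S$. Put $H=\prod h_v$ and $\kappa=\prod\kappa_v$. Then $H\kappa^{-\epsilon}$ is a height for $L_\epsilon$, with local measures
$$\mu_v=(h_v\kappa_v^{-\epsilon})^{-a}|\eta|_v .$$

For $\mathfrak p\notin S$, either $\kappa_{\mathfrak p}=1$ or $\kappa_{\mathfrak p}\ge q$. To decide which, choose $t\in\overline F_{\mathfrak p}$ with $|t|=h_{\mathfrak p}(\xi)^{-1}$. Then $\kappa_{\mathfrak p}=1$ exactly when $tz$ has nonzero reduction and $t^wy$ reduces into $Y^\flat$.

**3.2.** Let $K$ be $F$ or $F_v$. A class $\varphi\in H^1(K,G)$ defines a twisted vector space $E_\varphi(K)\subset E(\overline K)$, which carries the form $\eta$. We have
$$U^\flat(K)=\coprod_\varphi E^\flat_\varphi(K)/\operatorname{Aut}\varphi .$$
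We write $\varphi(x)$ for the class of a point $x$.

Let $\mathfrak p\notin S$, and let $\sigma\in H^1(F_{\mathfrak p},G)$ have inertia group $\langle g\rangle$. Put $j=j(\sigma)=0$ if $g=1$, $j=1$ if $\det g=-1$, and $j=2$ otherwise. Then $j\le f(\sigma)\le rj$, and $j=f(\sigma)$ when $\sigma$ is simple. Define
$$\mathcal M_{\mathfrak p}(\sigma)=\{\xi\in E^\flat_\sigma(F_{\mathfrak p}):\ \|y\|\le q^{jw/2},\ \|z\|=q^{j/2}\}.$$

**Lemma 3.2.1.**

1. *The set $\mathcal M_{\mathfrak p}(\sigma)$ has volume $(1-q^{-N})q^{ja/2-f(\sigma)}$, and $h_{\mathfrak p}=q^{j/2}$ on it. If $\sigma$ is not simple, then $\kappa_{\mathfrak p}\ge q$ on it.*
2. *Let $\xi\in E^\flat_\sigma(F_{\mathfrak p})$ satisfy $\kappa_{\mathfrak p}=1$. Then $\sigma$ is simple, and $h:=h_{\mathfrak p}(\xi)=q^{j/2+i}$ for an integer $i\ge0$. If $i=0$, then $\xi\in\mathcal M_{\mathfrak p}(\sigma)$. If $i>0$, then $\xi$ lies in one of at most $|G|$ lattices depending only on $\sigma$ and $i$. Each of these has volume at most $h^{a-2}$ and contains $\{\|y\|\le h^{w-1},\ \|z\|\le h\}$.*

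*Proof.* (1) Let $\varpi$ be a uniformizer. Over the maximal unramified extension, the unit ball of $Y_\sigma$ has a basis $\varpi^{a_i}e_i$, where the $e_i$ diagonalize $g$ and $0\le a_i<1$. The nontrivial eigenvalues come in inverse pairs, so $\sum a_i=f(\sigma)$. Thus the unit ball has volume $q^{-f(\sigma)}$. The nonzero absolute values on the twist of $\det$ form the set $q^{j/2+\mathbb Z}$. This gives the volume.

The vector $\tilde y=\varpi^{jw/2}y$ is in the unit ball, and its reduction is fixed by $g$. If $g\ne1$, then $|J_i(\tilde y)|<1$. Since $J_i(\tilde y)$ lies in the twist of $\det$, we get $|J_i(\tilde y)|\le q^{-j/2}$; this also holds for $g=1$. Hence $h_{\mathfrak p}=q^{j/2}$. If $f(g)\ge2$, the reduction of $\tilde y$ is outside $Y^\flat$.

(2) Here $h=\|z\|$, and we may take $t=1/z_i$ for a largest coordinate $z_i$. The reduction of $\tilde y=t^wy$ is fixed by $g$ and lies in $Y^\flat$, so $\sigma$ is simple. The form of $h$ and the case $i=0$ follow.

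If $i>0$, then $|J_l(\tilde y)|\le|t|<1$ for all $l$. By Lemma 2.1.1, there is a reflection $s$ with $|x_s(\tilde y)|,|x_s'(\tilde y)|\le|t|$. So $\xi$ lies in the lattice
$$\|z\|\le h,\qquad\|y\|\le h^w,\qquad|x_s(y)|,|x'_s(y)|\le h^{w-1}.$$
Any basis of this lattice has determinant of absolute value at most $h^{a-2}$. ∎

We also need the tame mass formula (see [LS1]). A tame cocycle is determined by its values on an inertia generator and on a Frobenius. Once the first value $g$ is fixed, the possible second values form a coset of the centralizer of $g$, or do not exist. Hence each conjugacy class of inertia generators contributes $1$ or $0$ to $\sum1/|\operatorname{Aut}\sigma|$. For a reflection pair, this gives
$$\sum_{\sigma\text{ simple}}\frac{q^{-f(\sigma)}}{|\operatorname{Aut}\sigma|}=1+\frac kq,\qquad m_{\mathfrak p}=1+\frac kq+O(q^{-2}).\tag{3.1}$$

## 4. Points above a fixed torsor

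**4.1.** In this paragraph we study thin sets.

Put $\mathcal G=G\rtimes\Gamma$. Cocycles correspond to sections $\Gamma\to\mathcal G$. Call an open subgroup $\mathcal G'\subset\mathcal G$ *horizontal* if it surjects onto $\Gamma$. Let $\Omega(\mathcal G')\subset H^1(F,G)$ be the set of classes represented by a section with image in $\mathcal G'$.

A subset of $H^1(F,G)$ is *thin* if it lies in a finite union of sets $\Omega(\mathcal G')$ with $\mathcal G'\ne\mathcal G$. The points $x$ with $\varphi(x)\in\Omega(\mathcal G')$ are the images of the rational points of a geometrically connected cover of $U^\flat$ of degree $[\mathcal G:\mathcal G']$. So the points above a thin set form a thin set.

The non-generic classes form a thin set. Indeed, let $F'$ be the splitting field of $G$. The image of a section $\varphi$ and the subgroup $\Gamma_{F'}$ generate a horizontal subgroup that meets $G$ in $\varphi(\Gamma_{F'})$. Only finitely many subgroups arise in this way.

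**Lemma 4.1.1.** *Let $Z\subset X(F)$ be thin. There exist a thin set $\Omega\subset H^1(F,G)$, a nonzero $R_0\in F[E]^G$, and a monic $P\in F[E]^G[\beta]$ with no root in $\overline F[E]$, with the following property. If $\xi$ lifts a point $x\in Z\cap U^\flat(F)$ with $\varphi(x)\notin\Omega$, then $R_0(\xi)=0$ or $P(\xi,\beta)$ has a root in $F$.*

*Proof.* Outside a proper closed subset, $Z$ comes from finitely many geometrically irreducible covers of degree at least two. Each is given birationally by a monic polynomial over $F[E]^G$.

Suppose such a polynomial has a root in $\overline F[E]$. Then the function field of the cover embeds in $\overline F(E)$, which is Galois over $F(X)$ with group $\mathcal G$. So it is the fixed field of a proper horizontal subgroup $\mathcal G'$. We put $\Omega(\mathcal G')$ in $\Omega$.

Let $P$ be the product of the remaining polynomials. Let $R_0$ vanish on all the closed subsets discarded along the way. ∎

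The next lemma is a uniform version of Dörge's argument.

**Lemma 4.1.2.** *Let $C$ be a positive integer and let $R\ge2$. Let $Q\in F[m,\beta]$ be monic in $\beta$, of degree at most $C$, with no root in $\overline F[m]$. Assume that:*

- *in every complex embedding of $F$, the roots of $Q(m,\cdot)$ have modulus at most $C$ for complex $|m|\le3R$;*
- *some positive integer $\Lambda\le R^C$ makes $\Lambda\beta$ integral whenever $m\in\mathbb Z$, $\beta\in F$ and $Q(m,\beta)=0$.*

*Then $Q(m,\cdot)$ has a root in $F$ for $O(R^{1-\gamma})$ integers $|m|\le R$. Here $\gamma>0$ and the implied constant depend only on $C$ and $F$.*

*Proof.* We may assume that $Q$ is squarefree and $R$ is large. Put $K=2C+4$ and $\gamma=K^{-2}$. Cut $[-R,R]$ into intervals of length $R^\gamma$. Discard those within distance $2R^{1/2}$ of a zero of the discriminant in some embedding. They contain $O(R^{1/2})$ integers.

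On the $R^{1/2}$-neighbourhood of a remaining interval, the roots are bounded holomorphic functions of $m$. Sort the solutions $(m,\beta)$ in this interval into $O(1)$ classes, according to the branch on which $\beta$ lies in each embedding.

Take $K+1$ solutions in one class. By Cauchy's estimates, all conjugates of their $K$-th divided difference are $O(R^{-K/2})$. Multiplying by $\Lambda\prod_{i<l}|m_i-m_l|\le R^{C+1}$ gives an algebraic integer whose conjugates are $O(R^{-1})$. It is therefore zero.

So each class lies on the graph of a polynomial of degree less than $K$. That polynomial is not a root of $Q$, so the class has $O(1)$ elements. ∎

**4.2.** In this paragraph we count points above a torsor.

Fix local classes $\sigma_v$ for $v\in S$. Fix nonempty sets $\mathcal B_v\subset E^\flat_{\sigma_v}(F_v)$ stable under $\operatorname{Aut}\sigma_v$. We take them compact and open at finite places, and finite unions of closed balls at infinite places. We write $\mathcal B$ both for their product and for its image in $\prod_{v\in S}U^\flat(F_v)$. Volumes are taken in $\prod E_{\sigma_v}(F_v)$.

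For $\varphi\in H^1(F,G)$, put
$$e(\varphi)=\prod_{\mathfrak p\notin S}q^{j(\varphi_{\mathfrak p})},\qquad D^S(\varphi)=\prod_{\mathfrak p\notin S}q^{f(\varphi_{\mathfrak p})}.$$
Then $e\le D^S\le e^r$. By Hermite's theorem, only finitely many classes have bounded $e$.

Suppose that $\varphi_v=\sigma_v$ for $v\in S$. Let $\mathcal P(\varphi)$ be the set of points above $\varphi$ that lie in $\mathcal B$ and in $\mathcal M_{\mathfrak p}(\varphi_{\mathfrak p})$ for all $\mathfrak p\notin S$. On this set, $\prod_{\mathfrak p\notin S}h_{\mathfrak p}=e(\varphi)^{1/2}$. Put
$$C_{\mathcal B}=\Delta_F^{-d/2}\operatorname{vol}(\mathcal B)\prod_{\mathfrak p\notin S}(1-q^{-N}).$$

**Proposition 4.2.1.** *Let $Z$ and $\Omega$ be as in Lemma 4.1.1.*

1. *For $\varphi\notin\Omega$, as $e=e(\varphi)\to\infty$,*
$$|\mathcal P(\varphi)-Z|=(1+o(1))\,\frac{C_{\mathcal B}\,e^{a/2}}{|\operatorname{Aut}\varphi|\,D^S(\varphi)} .$$
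2. *Let $\varphi$ be simple outside $S$, and let $\mathfrak m$ be an ideal prime to $S$ with $\omega(\mathfrak m)$ prime factors. Consider the points above $\varphi$ that lie in $\mathcal B$, lie in $\mathcal M_{\mathfrak p}(\varphi_{\mathfrak p})$ for $\mathfrak p\nmid\mathfrak m$ outside $S$, and satisfy $\kappa_{\mathfrak p}=1$ and $h_{\mathfrak p}=q^{j/2+v_{\mathfrak p}(\mathfrak m)}$ for $\mathfrak p\mid\mathfrak m$. Their number is*
$$O\big(|G|^{\omega(\mathfrak m)}(e\,N\mathfrak m^2)^{a/2-1}\big).$$

*Proof.* (1) Impose $\|y\|\le q^{jw/2}$ and $\|z\|\le q^{j/2}$ outside $S$, and impose $\mathcal B_v$ at the finite places of $S$. These conditions define a bounded number of cosets of a lattice in $E_\varphi(F\otimes\mathbb R)$.

*The lattice is dense.* Let $\mathcal Y$ be the lattice of those $y\in Y_\varphi(F)$ of norm at most $1$ at all finite places. Its covolume is $\ll D^S\le e^r$. Its nonzero vectors have length $\gg1$, by the product formula. By Minkowski's second theorem, all its successive minima are $\ll e^r$.

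Put $\mathfrak d=\prod_{\mathfrak p\notin S}\mathfrak p^{j}$. Up to bounded index, the $y$-part of our lattice is $\mathfrak d^{-w/2}\mathcal Y$. The ideal $\mathfrak d^{-w/2}$ has a nonzero element all of whose conjugates are $\ll e^{-w/(2n_F)}$. So the minima of the $y$-part are $\ll e^{-1}$.

The $z$-part is a sum of $N$ copies of a rank one $\mathcal O_F$-module of covolume $\asymp e^{-1/2}$. The minima of a rank one module are all comparable. So our lattice has a reduced basis $(b_i)$ of vectors of length $\ll e^{-1/(2n_F)}$.

*The main term.* It follows that the number of lattice points in $\mathcal B$ is asymptotic to the volume divided by the covolume. The same holds under any fixed set of congruence conditions.

The points with $\|z\|_{\mathfrak p}<q^{j/2}$ form a proportion $O(q^{-N})$, uniformly in $\mathfrak p$. This is because $z\ne0$ on $\mathcal B$ and the minima of the $z$-part are comparable. So we may impose $\|z\|_{\mathfrak p}=q^{j/2}$ at all $\mathfrak p\notin S$. Lemma 3.2.1(1), together with the free action of $\operatorname{Aut}\varphi$, gives the stated formula for $|\mathcal P(\varphi)|$.

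*The thin set.* In the basis $(b_i)$, the points of $\mathcal B$ lie in a box with sides $\asymp1/|b_i|$. So a nonzero polynomial of bounded degree vanishes at a proportion $O(e^{-1/(2n_F)})$ of them. This disposes of $R_0$.

By Bertini's theorem, applied to the irreducible factors of $P$, there is a nonzero polynomial $R_1$ on $E\times E$ with the following property: if $R_1(\xi,b)\ne0$, then $P(\xi+mb,\beta)$ has no root in $\overline F[m]$. Choose a nonzero combination $b$ of the $b_i$, with bounded integer coefficients, such that $R_1(\cdot,b)\ne0$. Discard the points where $R_1(\xi,b)=0$.

The remaining points lie on progressions $\xi+\mathbb Zb$, and each progression meets $\mathcal B$ only for $|m|\le R$, where $R\asymp1/|b|$. Each progression has $\gg R$ points in a fixed neighbourhood of $\mathcal B$. So the number of progressions is $\ll|\mathcal P(\varphi)|/R$.

Apply Lemma 4.1.2 to $Q(m,\beta)=P(\xi+mb,\beta)\in F[m,\beta]$. Its roots are bounded because $\xi+mb$ is bounded. Their denominators divide a bounded power of a bounded multiple of $e$, and $R\gg e^{1/(2n_F)}$. So the hypotheses hold with $C$ independent of $\varphi$. The points of $Z$ therefore form a proportion $O(R^{-\gamma})$.

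(2) By Lemma 3.2.1, the points lie in at most $|G|^{\omega(\mathfrak m)}$ lattices of covolume $\gg(eN\mathfrak m^2)^{1-a/2}$. The $y$-part of each contains $\mathfrak d^{1-w/2}\mathfrak m^{1-w}\mathcal Y$. As in (1), all the minima are $O(1)$, and the bound follows. ∎

## 5. Number of torsors of bounded conductor

We now assume Conjecture 1.2.1. Let $\rho(\varphi)$ be the product of the norms of the $\mathfrak p\notin S$ at which $\varphi$ is not simple.

**5.1.** In this paragraph we prove upper bounds for an arbitrary pair.

Apply part (1) of the conjecture to $L_{2\epsilon}$, and use Proposition 2.3.1(1). Outside a thin set $Z$, there are $O(B^a(\log2B)^{k-1})$ points with $H\kappa^{-2\epsilon}\le B$. This includes the case $k=0$, where $a(L_{2\epsilon})<a$.

If $H\kappa^{-\epsilon}\le B$ and $\kappa\ge M$, then $H\kappa^{-2\epsilon}\le BM^{-\epsilon}$. So for $B,M\ge1$,
$$|\{x\in U^\flat(F)-Z:\ H\kappa^{-\epsilon}\le B,\ \kappa\ge M\}|\ll B^a(\log2B)^{k-1}M^{-\epsilon}.\tag{5.1}$$

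**Proposition 5.1.1.** *There is a thin set $\Omega\subset H^1(F,G)$ such that, for $T,M\geq1$,*
$$|\{\varphi\notin\Omega:\ D^S(\varphi)\le T,\ \rho(\varphi)\ge M\}|\ll T(\log2T)^{k-1}M^{-\epsilon/2}.$$

*Proof.* Take $\Omega$ from Lemma 4.1.1. We may fix the classes $\sigma_v$ for $v\in S$ and ignore finitely many $\varphi$.

Consider those $\varphi$ with $D^S\asymp T$ and $e\asymp2^{-i}T$, where $i\ge0$. Since $D^S/e\le\rho^r$, they have $\rho\gg2^{i/r}$. Also $\log e\asymp\log T$.

By Proposition 4.2.1(1), each of them carries $\gg e^{a/2}/T$ points outside $Z$. By Lemma 3.2.1(1), these points have $H\ll e^{1/2}$ and $\kappa\ge\rho$. By (5.1), the number of such $\varphi$ is
$$\ll T(\log2T)^{k-1}\max(M,2^{i/r})^{-\epsilon}.$$
Sum over $i$, and then over dyadic ranges of $D^S$. ∎

For a horizontal subgroup $\mathcal G'$, let $k(\mathcal G')$ be the number of $\mathcal G'$-conjugacy classes of reflections in $\mathcal G'\cap G$.

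**Proposition 5.1.2.** *Let $\mathcal F\subset\Omega(\mathcal G')$. Suppose that $k(\mathcal G'')\le k_0$ for every horizontal $\mathcal G''\subset\mathcal G'$ such that $\Omega(\mathcal G'')$ meets $\mathcal F$. Then, for some $\gamma>0$,*
$$|\{\varphi\in\mathcal F:\ D^S(\varphi)\le T,\ \rho(\varphi)\ge M\}|\ll T(\log2T)^{k_0-1}M^{-\gamma}.$$

*Proof.* We use induction on the order of $G'=\mathcal G'\cap G$. We may assume that $\mathcal F$ is not empty. Choose a section $\psi$ with image in $\mathcal G'$.

Twisting by $\psi$ identifies $\mathcal G'$ with $G'_\psi\rtimes\Gamma$, and $\Omega(\mathcal G')$ with the image of $H^1(F,G'_\psi)$. It changes $D^S$ and $\rho$ by bounded factors. If $G'=1$, there is only one class.

Otherwise, apply Proposition 5.1.1 to the pair $(G'_\psi,V_\psi)$, which has $k(\mathcal G')\le k_0$ orbits of reflections. This gives the bound outside finitely many sets $\Omega(\mathcal G'')$ with $\mathcal G''\subsetneq\mathcal G'$. The induction hypothesis applies to each of these. ∎

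**5.2.** In this paragraph $(G,V)$ is a reflection pair, and we prove Theorem A.

Apply part (2) of the conjecture to $L_\epsilon$. Let $\theta=\prod_{v\in S'}\theta_v$ be a finite product of bounded nonnegative functions on the $X(F_v)$, each continuous almost everywhere. Then
$$|\{x\notin Z:\ H\kappa^{-\epsilon}\le\theta(x)B\}|=\Big(\frac1{a(k-1)!}\int\theta^a\,d\tau+o(1)\Big)B^a(\log B)^{k-1}.\tag{5.2}$$
For positive continuous $\theta_v$, this is the conjecture for another metric. The general case follows by approximation from above and below, as in [P1, §3].

Under this equidistribution, any further thin set contributes $o(B^a(\log B)^{k-1})$ points [LT, Theorem 2.4]. So we may enlarge $Z$. We arrange that (5.1) and (5.2) both hold, that $\Omega$ satisfies Lemma 4.1.1 and contains the non-generic classes, and that $Z$ contains all points above $\Omega$.

**Proposition 5.2.1.** *Fix $\sigma_v$ for $v\in S$. Let $\mathcal F$ be the set of $\varphi\notin\Omega$ that have these localizations and are simple outside $S$. Put*
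$$c_\sigma=(\zeta^*)^k\prod_{v\in S}\frac{\lambda_v}{|\operatorname{Aut}\sigma_v|}\prod_{\mathfrak p\notin S}\lambda_{\mathfrak p}\Big(1+\frac kq\Big).$$
*Then*
$$\sum_{\varphi\in\mathcal F,\ D^S(\varphi)\le T}\frac1{|\operatorname{Aut}\varphi|}\sim\frac{c_\sigma}{2^k(k-1)!}\,T(\log T)^{k-1}.$$

*Proof.* On $\mathcal F$ we have $e=D^S$. Let $\mathcal N(B)$ be the union of the sets $\mathcal P(\varphi)-Z$ over $\varphi\in\mathcal F$ with $e(\varphi)\le B^2$. We first count $\mathcal N(B)$.

Let $\mathcal M_{\mathfrak p}\subset U^\flat(F_{\mathfrak p})$ be the union of the images of the $\mathcal M_{\mathfrak p}(\sigma)$ with $\sigma$ simple. By Lemma 3.2.1(1) and (3.1),
$$\int_{\mathcal M_{\mathfrak p}}h_{\mathfrak p}^{-a}|\eta|=(1-q^{-N})(1+k/q).$$

Let $S'$ consist of $S$ and the primes of norm at most $M$. Put
$$\theta_v=\mathbf 1_{\mathcal B_v}h_v\kappa_v^{-\epsilon}\quad(v\in S),\qquad\theta_{\mathfrak p}=\mathbf 1_{\mathcal M_{\mathfrak p}}\kappa_{\mathfrak p}^{-\epsilon}\quad(\mathfrak p\in S'-S).$$
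Let $\mathcal N_M(B)$ be the set counted in (5.2). It contains $\mathcal N(B)$. For $v\in S$, we have $\int\theta_v^a\,d\mu_v=\operatorname{vol}(\mathcal B_v)/|\operatorname{Aut}\sigma_v|$. Since the product defining $\tau$ converges, $\int\theta^ad\tau$ tends to $C_{\mathcal B}c_\sigma$ as $M\to\infty$.

We bound the number of $x\in\mathcal N_M(B)-\mathcal N(B)$, with constants independent of $M$. If $\kappa_{\mathfrak p}(x)>1$ for some $\mathfrak p\notin S'$, then $\kappa\ge M$. By (5.1), there are $O(B^a(\log B)^{k-1}M^{-\epsilon})$ such points.

Otherwise Lemma 3.2.1(2) shows that $\varphi(x)\in\mathcal F$. It also shows that $x$ is counted in Proposition 4.2.1(2), for an ideal $\mathfrak m\ne1$ prime to $S'$ with $e\,N\mathfrak m^2\le B^2$. By that proposition and Proposition 5.1.1, the number of these points is
$$\ll\sum_{N\mathfrak m>M}|G|^{\omega(\mathfrak m)}B^{a-2}\cdot\frac{B^2}{N\mathfrak m^2}(\log B)^{k-1}.$$
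The series $\sum|G|^{\omega(\mathfrak m)}N\mathfrak m^{-2}$ converges. Letting $M\to\infty$, we obtain
$$|\mathcal N(B)|\sim\frac{C_{\mathcal B}c_\sigma}{a(k-1)!}B^a(\log B)^{k-1}.$$

Now compare with Proposition 4.2.1(1), and put $T=B^2$. The factor $C_{\mathcal B}$ cancels, and
$$\sum_{\varphi\in\mathcal F,\ e(\varphi)\le T}\frac{e(\varphi)^{a/2-1}}{|\operatorname{Aut}\varphi|}\sim\frac{c_\sigma}{a\,2^{k-1}(k-1)!}T^{a/2}(\log T)^{k-1}.$$
Partial summation removes the weight $e^{a/2-1}$ and multiplies the constant by $a/2$. ∎

*Proof of Theorem A.* Enlarge $S$ so that the conditions in the definition of a conductor hold outside $S$. Then $D\gg D^S$.

Let $S'$ consist of $S$ and the primes of norm at most $M$. Apply Proposition 5.2.1 with $S'$ in place of $S$, and sum over the local classes at $S'$. This counts the classes outside $\Omega$ that are simple outside $S'$. The result is the formula of Theorem A, with $m_{\mathfrak p}$ replaced by $1+k/q$ for $\mathfrak p\notin S'$.

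The other classes outside $\Omega$ have $\rho\ge M$, so Proposition 5.1.1 bounds them. Letting $M\to\infty$ and using (3.1), we obtain the formula for the classes outside $\Omega$. All these classes are generic.

It remains to bound the generic classes in $\Omega$. Let $\mathcal G''\ne\mathcal G$ be a horizontal subgroup containing the image of a generic section. Conjugation by this image induces every inner automorphism of $G$. So $\mathcal G''\cap G$ is a proper normal subgroup of $G$, and it misses a class of reflections. Hence $k(\mathcal G'')\le k-1$. By Proposition 5.1.2, these classes contribute $O(T(\log T)^{k-2})$. ∎

## 6. Number fields and class groups

**6.1.** *Proof of Corollary B.* Take $G=S_n$ with its permutation representation. The reflections are the transpositions, and the Artin conductor is the discriminant. So (1) is a case of Theorem A.

Extensions of degree $n$ correspond to transitive classes $\varphi$. Suppose that $\mathcal G''$ contains the image of such a class. The transpositions in $\mathcal G''\cap G$ are the edges of a disjoint union of complete graphs, which $\varphi(\Gamma)$ permutes transitively. So $k(\mathcal G'')\le1$.

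By Proposition 5.1.2, there are $O(TM^{-\gamma})$ extensions with discriminant at most $T$ and $\rho\ge M$. The same proposition, with $\mathcal G'=\varphi(\Gamma)\times\Gamma$ and $k_0=0$, shows that only $o(T)$ extensions have no transposition in their Galois group.

Let $K'/F$ be an extension whose group contains a transposition. The complete graphs above are blocks of some size $m\ge2$. They define a subfield $K$ over which $K'$ is an $S_m$-extension, and the Galois group is the wreath product of $S_m$ by the Galois group of $K/F$.

Conversely, let $K'$ be an $S_m$-extension of $K$ whose group over $F$ contains a transposition. Then $K$ is the subfield just defined, and every $F$-automorphism of $K'$ fixes $K$ pointwise. By (1) over $K$, the number of extensions $K'$ belonging to a fixed $K$ is therefore $(c_K+o(1))T$, with $c_K>0$.

A prime outside $S$ that ramifies in $K$ is not simple for $K'$. By Hermite's theorem, all but finitely many $K$ force $\rho\ge M$. So these asymptotic formulas can be summed over any set of fields $K$. This proves (2) and (3). ∎

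**6.2.** *Proof of Corollary C.* Let $\mathcal A$ be the kernel of the product map $\mu_\ell^n\to\mu_\ell$. Let $G=\mathcal A\rtimes S_n$ act on $\mathbb Q^n$ by monomial matrices. Since $\ell\nmid n$, the group $\mu_\ell^n$ is the product of $\mathcal A$ and the scalars. So every reflection is conjugate under $\mathcal A$ to a transposition. Thus we have a reflection pair with $k=1$.

A $G$-torsor over $\mathbb Q$ or $\mathbb Q_v$ consists of an étale algebra $K$ of degree $n$ and a torsor under the twist $\mathcal A_K$. The latter is given by a class $\alpha\in K^\times/K^{\times\ell}$ of trivial norm. In sums weighted by automorphisms, the pair $(K,\alpha)$ has weight $1/(|\operatorname{Aut}K|\,|H^0(\mathcal A_K)|)$.

At a prime $p$, let $D_p$ be the $p$-part of the discriminant of $K$ if $\alpha$ is represented by a unit, and $\infty$ otherwise. Let $D_\infty$ be $1$ for the given signature, and $\infty$ otherwise.

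For almost all $p$, the class $\alpha$ is represented by a unit exactly when it is trivial on inertia. This holds for all simple classes, and in that case $f$ is the exponent of the discriminant. So $D$ is a conductor.

We compare the local masses with those for $S_n$. We have $|\mathcal O_K^\times/\ell|/|\mu_\ell(K)|=|\ell|_p^{-n}$ for an étale $\mathbb Q_p$-algebra $K$ of degree $n$. So the mass at $p$ is multiplied by $|\ell|_p^{1-n}$. The mass at infinity is multiplied by $\ell^{-r_2}$. The product of these factors is $\ell^u$, where $u=r_1+r_2-1$.

For an $S_n$-field $K$, let $\operatorname{Sel}^0(K)$ be the group of classes $\alpha$ of trivial norm whose ideal is an $\ell$-th power. Apart from $K=\mathbb Q(\sqrt{-3})$, we have
$$H^0(\mathcal A_K)=1,\qquad|\operatorname{Sel}^0(K)|=\ell^u\,|\mathrm{Cl}(K)[\ell]| .$$
By Theorem A for $G$ and for $S_n$, the average number of generic $\alpha\in\operatorname{Sel}^0(K)$ is $\ell^u$. The class $\alpha=1$ is not generic. It remains to show that there are $o(T)$ non-generic pairs $(K,\alpha)$ with $\alpha\ne1$.

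Let $G'$ be the image of $\Gamma_{\mathbb Q(\mu_\ell)}$ for such a pair. Suppose that $G'$ contains a reflection. Its image in $S_n$ is normal and contains a transposition, so it is $S_n$. The $S_n$-module $\mathcal A$ is irreducible and $G'\ne G$, so $G'\to S_n$ is an isomorphism.

The lifts to $G'$ of the transpositions $(i,i+1)$ are then reflections. Conjugating by an element of $\mathcal A$ turns them all into permutation matrices. So $\alpha$ becomes trivial over $\mathbb Q(\mu_\ell)$. As $\ell\nmid[\mathbb Q(\mu_\ell):\mathbb Q]$, we get $\alpha=1$, a contradiction.

Hence $G'$ contains no reflection. Proposition 5.1.2 with $k_0=0$, applied to the finitely many horizontal subgroups described in 4.1, gives the bound $o(T)$. So the average of $\ell^u|\mathrm{Cl}(K)[\ell]|$ is $1+\ell^u$. ∎
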